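# Shortest paths in critical percolation are not Schramm–Loewner evolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the basis of simulations, Posé, Schrenk, Araújo and Herrmann proposed that the shortest open crossing in critical planar percolation converges to SLE$_\kappa$ with $\kappa\approx1.04$. We show that this is false, even locally. For site percolation on the triangular lattice, every subsequential scaling limit of the shortest path is singular with respect to SLE$_\kappa$, for every $\kappa$ and in every disc. We alter the configuration so that the new shortest path coalesces exactly with the old one outside three prescribed arcs. This reveals a dependence between distant parts of the path that SLE does not have.

## 1. Introduction

The interfaces of critical planar percolation are described by SLE$_6$ [Smi01]. Much less is known about shortest open paths. Their length is the *chemical distance*, and finding its growth exponent $\beta$ is one of Schramm's problems [Sch07]. Aizenman and Burchard [AB99] proved a lower bound strictly above $1$, and Damron, Hanson and Sosoe [DHS21] an upper bound strictly below $4/3$. Simulations give $\beta\approx1.1308$ [ZYDZ12]. Recently, Đanković, Markering, Miller and Yuan [DMMY26] proved that the rescaled chemical distance converges to the CLE$_6$ metric constructed in [AMY25, MY25].

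These results do not identify the limiting *curve*. Posé, Schrenk, Araújo and Herrmann [PSAH14] measured its winding, left-passage probability and Loewner driving function. They found agreement with SLE$_\kappa$ for $\kappa\approx1.04$, which also matches $\beta=1+\kappa/8$.

Since the limiting metric is only conformally covariant, one may doubt that its geodesics are conformally invariant. However, a curve without conformal invariance can still be locally absolutely continuous with respect to SLE.

The closest earlier result is the theorem of Miller and Qian [MQ20] that geodesics of Liouville quantum gravity (LQG) are not SLEs. Their proof uses that LQG geodesics are far less likely than SLE to cross an annulus many times. In percolation, closed arms can force any fixed number of crossings at polynomial cost, so a different obstruction is needed.

**Theorem 1** (informal). *No piece of the scaling limit of the shortest path looks like an SLE.*

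### 1.1. The model and the main result

Let $\mathbb T$ be the triangular lattice, with sites open independently with probability $1/2$. Fix a bounded domain $\Omega$ and disjoint compact sets $K_1,K_2\subset\overline\Omega$. Consider open paths of $n^{-1}\mathbb T$ in $\Omega$ that start within $1/n$ of $K_1$ and end within $1/n$ of $K_2$. Assume that such a path exists with probability bounded away from zero, as for opposite sides of a rectangle.

Let $\gamma_n$ be the shortest such path. To break ties, give each site $v$ a fixed weight $1+\epsilon_v$ and minimise the total weight. Here $\epsilon_v>0$, $\sum_v\epsilon_v<1$, and distinct finite sets have distinct weights.

Let $\rho$ be the uniform distance between curves modulo increasing reparametrisation. Conditioned on existence, the curves $\gamma_n$ are tight for $\rho$ [AB99]. Let $\gamma$ be a subsequential limit in law. For an open set $U$, write $\gamma|_U$ for the collection of maximal subcurves of $\gamma$ in $U$.

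**Theorem 2** (formal). *Let $U$ be an open disc with $\overline U\subset\Omega\setminus(K_1\cup K_2)$. Let $\kappa\ge0$, and let $\eta$ be a chordal SLE$_\kappa$ in a Jordan domain containing $\overline U$. Then the law of $\gamma|_U$ on $\{\gamma\cap U\neq\emptyset\}$ and the law of $\eta|_U$ on $\{\eta\cap U\ne\emptyset\}$ are mutually singular.*

### 1.2. Proof outline

We first show that chemical length is comparable to $\beta$-dimensional Minkowski content. Length can therefore be read from the curve up to a constant, and only $\kappa=8(\beta-1)$ remains to be excluded.

We then study a rare shape which we call a *ladder*. It is a long hairpin of width $2$ whose sides have very small length. The sides carry $N$ facing pairs of *spots* of radius $1/N$. In the spots, and in a unit disc at the bend, the curve has more freedom.

For SLE, the arc at the bend can be resampled. It is therefore long with probability bounded below uniformly in $N$.

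For a shortest path, a long bend forbids every short open rung between the sides. Once the bend is short-circuited, a rung can be added at any of the $N$ pairs of spots, at a cost of at most $CN^{9/10}$ in probability. The $N$ resulting events are disjoint, so long bends are rare. Counting ladders separates the two laws.

The modification adapts the key idea of Bhatia and Kavvadias [BK25], who build on Gwynne and Miller [GM21]. They route an LQG geodesic through a chosen configuration by making thin tubes cheap, in a way that keeps the existing geodesics optimal. Uniqueness of geodesics then turns forced intersections into exact coalescence. Here Harris' inequality replaces their bump functions, and closed barriers force the intersections.

Three other ideas are borrowed. Local modification along geodesics goes back to [vdBK93]. Applying Harris' inequality after conditioning on the geodesic appears in [DEP24]. The final count is in the spirit of [DG23].

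**Notational comments.** We write $B(z,r)$ and $A(z;r,r')$ for open discs and annuli, $\mathbb D=B(0,1)$, and $|P|$ for the number of sites of a path $P$. If a curve meets $\overline B$, its *$B$-arc* is the part between its first and last visits to $\overline B$. For compact $K$, set
$$\operatorname{Cont}(K)=\limsup_{r\to0}\,r^{\beta-2}\operatorname{Area}\{z:\operatorname{dist}(z,K)<r\}.$$

## 2. Preliminaries

### 2.1. Percolation

We freely use the Russo–Seymour–Welsh (RSW) bounds and Harris' inequality. We also need two estimates, valid in the limit of small mesh.

- By Cardy's formula [Smi01], an annular sector of angle $\theta$ and ratio of radii $M\ge2$ has a radial open crossing with probability at least $c_\theta M^{-\pi/(3\theta)}$.
- An annulus of ratio $M$ is crossed by two distinct open clusters of that annulus with probability at most $M^{-5/4+o(1)}$ [SW01].

The convergence theorem of [DMMY26, Theorem 1.1] enters only through the following consequence, stated on $\mathbb T$.

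**Proposition 3** ([DMMY26]). *There is a positive function $q$, regularly varying at infinity with index $\beta$, with the following property. For every $\epsilon>0$ there is $\delta>0$ such that, for all large $r$, with probability at least $1-\epsilon$:*

*(a) if an open path in $B(0,r)$ has diameter at most $\delta r$ and lies in a cluster of diameter at least $\epsilon r$, then its endpoints are joined by an open path with at most $\epsilon q(r)$ sites;*

*(b) every open path that meets $B(0,r)$ and has diameter at least $\epsilon r$ has at least $\delta q(r)$ sites.*

Here $q$ is the normalisation of the chemical distance. Part (a) is equicontinuity with respect to the path-diameter metric, and (b) is non-degeneracy of the limit. Regular variation follows from convergence along all scales.

By [AB99, DHS21], $1<\beta<4/3$. On $n^{-1}\mathbb T$ we write $\operatorname{len}(P)=|P|/q(n)$.

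**Lemma 4.** *For $\epsilon>0$ there is $K$ such that, for large $r$, the following holds with probability at least $1-\epsilon$. Let $P\subset B(0,r)$ be any self-avoiding open path or circuit in a cluster of diameter at least $\epsilon r$. Then there is an open path $P'$ with the same endpoints, $\rho(P,P')\le\epsilon r$ and $|P'|\le Kq(r)$.*

*Proof.* By (b), choose $\epsilon'$ so that, with high probability, open paths meeting $B(0,r)$ with at most $\epsilon'q(r)$ sites have diameter below $\epsilon r/2$. Cut $P$ into pieces of diameter at most $\delta r$, with $\delta$ so small that (a) replaces each piece by such a path. The number of pieces needed is tight, uniformly over $P$, by [AB99]. ∎

### 2.2. SLE

Let $\eta$ be chordal SLE$_\kappa$ in a simply connected domain $D$. Every subarc compactly contained in $D$ has upper Minkowski dimension $d=\min(1+\kappa/8,2)$; see [LR15] for $\kappa<8$. For $0<\kappa\le4$, the curve is simple and has the following properties.

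**(S1)** Let $\overline B\subset D$ be a disc. Given the parts of $\eta$ before and after its $B$-arc, that arc is SLE$_\kappa$ in the remaining domain. This follows from the Markov property and reversibility [Zha08].

**(S2)** Suppose that $D'\subset D$ is simply connected and agrees with $D$ near both endpoints. Then SLE$_\kappa$ in $D'$ is absolutely continuous with respect to SLE$_\kappa$ in $D$ [LSW03].

**(S3)** The $d$-dimensional Minkowski content of subarcs defines a non-atomic measure $\mu$. A conformal map $f$ transforms it with weight $|f'|^d$, and
$$\mathbb E\,\mu(dz)=c_\kappa\operatorname{crad}_D(z)^{d-2}\sin(\pi\omega(z))^{8/\kappa-1}\,dz .$$
Here crad is the conformal radius and $\omega$ is the harmonic measure of the left boundary [LR15].

**(S4)** The probability of an unforced crossing of a quadrilateral tends to zero, uniformly, as its extremal length tends to infinity [KS17].

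## 3. Estimates for the chemical distance

### 3.1. Length and Minkowski content

Tile the plane by closed squares of side $r$. The next two lemmas concern $\mathbb T$ and all large $r$.

**Lemma 5.** *There is $c>0$ such that, for each square $S$ and $m\ge100$, the following holds with probability at least $1-e^{-m}$. Every open path that meets $S$, and meets $m'\ge m$ squares in total, has at least $cm'q(r)$ sites.*

*Proof.* Call a square $S'$ slow if every open path from $S'$ to $\partial(3S')$ has at least $\delta q(r)$ sites. These events have finite range of dependence. By Proposition 3(b), their probabilities are close to one when $\delta$ is small.

A Peierls bound shows that, with probability at least $1-e^{-m}$, half the squares of every connected set of at least $m$ squares containing $S$ are slow. The squares $3S'$ have bounded overlap, which gives the claim. ∎

On $n^{-1}\mathbb T$, apply this to squares of side $t/k$. Outside an event of probability $Ck^2e^{-ck}$, every open path of diameter at least $t/100$ meeting $B(z,t)$ has length at least $ck^{1-\beta}t^\beta$. In particular, for all $t,u>0$,
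$$\limsup_n\mathbb P\big(\text{some open }P\text{ meets }B(z,t),\ \operatorname{diam}P\ge t/100,\ \operatorname{len}P\le ut^\beta\big)\le Cu.\tag{3.1}$$

The upper bound uses that pivotal points have dimension less than one. This comparison also underlies [AMY25].

**Lemma 6.** *There are constants $M,C$ and variables $X_S$ with $\mathbb EX_S^3\le C$ such that the following holds. Each $X_S$ is determined by the sites within distance $Mr$ of $S$. A shortest open path whose endpoints lie outside this neighbourhood, in any domain containing it, has at most $X_Sq(r)$ sites in $S$.*

*Proof.* Call a square of side $s$ and centre $x$ *good* if the inner endpoints of any two open crossings of $A(x;3s,Ms/10)$ are joined by an open path in $A(x;2s,Ms/5)$ with at most $Kq(s)$ sites. A shortest path has at most $Kq(s)$ sites in a good square.

By the bound on two crossing clusters and Lemma 4, we can choose an integer $M$, and then $K$ and $s_*$, so that every square of side at least $s_*$ is bad with probability at most $M^{-9/8}$.

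Subdivide $S$ into squares of side $rM^{-j}$, for as long as this is at least $s_*$. Let $N_j$ count the squares of level $j$ that are bad together with all their ancestors. The annuli of these ancestors are disjoint.

Consider three squares of level $j$. Suppose the closest two are at distance about $rM^{-a}$, and the third is at distance about $rM^{-b}$ from them, where $b\le a\le j$. Select the ancestors of the first square at levels not within $2$ of $a$ or $b$. Select also those of the second at levels above $a+2$, and those of the third at levels above $b+2$. The selected annuli are pairwise disjoint. There are at most $CM^{2(3j-a-b)}$ such triples, so
$$\mathbb EN_j^3\le C\sum_{a,b\ge0}M^{(2-9/8)(3j-a-b)}\le CM^{21j/8}.$$

Cover $S$ by its maximal good squares and the remaining squares of the last level. Since $\beta>1$, regular variation gives $q(rM^{-j})\le CM^{-j}q(r)$. We may therefore take $X_S=C(1+\sum_jM^{-j}N_j)$, which is bounded in $L^3$. ∎

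**Proposition 7.** *There is a universal constant $C_*\ge1$ with the following property. Couple the curves so that $\gamma_n\to\gamma$ almost surely. Suppose that, on an event $E$, random subpaths $\alpha_n$ of $\gamma_n$ converge to a non-constant curve $\alpha\subset\Omega\setminus(K_1\cup K_2)$. Then $0<\operatorname{Cont}(\alpha)<\infty$ almost surely on $E$. Moreover, on $E$ and outside an event whose probability tends to zero,*
$$C_*^{-1}\operatorname{Cont}(\alpha)\le\operatorname{len}(\alpha_n)\le C_*\operatorname{Cont}(\alpha).$$

*Proof.* We may assume that the diameter of $\alpha$ and its distance to $\partial\Omega\cup K_1\cup K_2$ both exceed a fixed $\delta$. Let $m_r$ be the number of squares of side $r$ that $\alpha_n$ meets. For large $n$, $r^2m_r$ is comparable to the area of the $r$-neighbourhood of $\alpha$.

Lemma 5 gives $\operatorname{len}(\alpha_n)\ge cr^\beta m_r$. The failure probability is at most $C_\Omega r^{-2}e^{-c\delta/r}$, which is summable over dyadic $r$.

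For the converse we use [CGGK93]: for i.i.d. non-negative weights on $\mathbb Z^2$ with a finite moment of order greater than $2$, the largest weight of a connected set of $m$ vertices containing the origin is at most $Cm$ for all large $m$, almost surely.

The variables $X_S$ split into boundedly many families of independent variables with tails at most $Ct^{-3}$. The squares met by $\alpha_n$ can be joined to a point of $\delta\mathbb Z^2$ by adding $O(m_r)$ squares, and only finitely many such points are relevant. Hence $\operatorname{len}(\alpha_n)\le Cr^\beta m_r$, with probability tending to one as $n\to\infty$ and then $r\to0$.

The upper bound and Proposition 3(b) show that $\operatorname{len}(\alpha_n)$ is tight in $(0,\infty)$. Using the lower bound simultaneously over a long range of dyadic $r$, and the upper bound at one small $r$, gives both claims. ∎

### 3.2. Short circuits and rungs

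Put $c^\pm=(0,\pm1)$ and $H=[-8,8]\times[-\frac12,\frac12]$. Let $V\subset B(0,4)$ be the rhombus with opposite vertices $c^\pm$ and angle $5\pi/6$ at each of them.

**Lemma 8.** *The following hold on $n^{-1}\mathbb T$ for all large $n$.*

*(i) For every $m>0$, with probability at least $c(m)>0$, the annulus $A(z;\frac16,\frac14)$ contains an open circuit around $z$ of length at most $m$.*

*(ii) There are constants $L_0,m_0,c>0$ such that, for each $\sigma\in(0,\frac1{10})$, the following two events occur together with probability at least $c\sigma^{9/10}$.*

- *The set $V\cup B(c^+,\sigma/2)\cup B(c^-,\sigma/2)$ contains a connected open set of length at most $L_0$, which includes a circuit around $c^\pm$ in each $A(c^\pm;\sigma/6,\sigma/2)$.*
- *Every open path in $H$ of diameter at least $1/8$ has length greater than $m_0$.*

*Proof.* For (i), glue $O(k)$ crossings of rectangles of size $1/k$. By RSW and Lemma 4, each exists and has length at most $Kk^{-\beta}$ with probability bounded below. Apply Harris' inequality, with $k$ so large that $CKk^{1-\beta}\le m$.

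For (ii), let $r=M^{-j}/4$ with $j\ge0$. Ask for two open paths in $V$, each of length at most $Kr^\beta$:

- a radial crossing of $A(c^\pm;r/(2M),r)$ inside the central wedge of angle $0.81\pi$;
- a side-to-side crossing of that wedge inside $A(c^\pm;r/2,r)$.

Apply Cardy's formula to the wedge of angle $4\pi/5$, and then Lemma 4. With $K=K(M)$, this increasing event has probability at least $cM^{-5/12}$. That exceeds $M^{-9/20}$ for large $M$.

Impose these events at both vertices until $r<\sigma/6$. Add the two circuits, each of length at most $K$. By Harris' inequality, all this has probability at least $c\sigma^{9/10}$. It does not depend on the sites in $H$, and the total length is bounded.

Finally, join the two halves by an open lengthwise crossing of $[-0.01,0.01]\times[-0.95,0.95]$ of length at most $K$. This has probability at least some $c_1>0$. By (3.1), choose $m_0$ so that the second event in (ii) fails with probability at most $c_1/2$. The intersection of these last two events is increasing in the sites outside $H$. Harris' inequality, conditionally on the sites in $H$, completes the proof. ∎

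## 4. Resampling an arc of SLE

In Sections 4 and 5 we take $\kappa=8(\beta-1)\in(0,8/3)$, so that $d=\beta$.

**Lemma 9.** *If the endpoints of $\eta$ are joined in $D$ by a curve of Euclidean length $\ell$, then for every Borel set $E\subset D$,*
$$\mathbb E\,\mu(E)\le C\ell^{2-\beta}\operatorname{Area}(E)^{\beta-1}.$$

*Proof.* Let $f$ map the strip $\{u+iv:0<v<\pi\}$ conformally onto $D$, sending its ends to the endpoints. We have $\beta-3+8/\kappa=(2-\beta)(8/\kappa-1)$. Hence (S3) and Hölder's inequality give
$$\mathbb E\,\mu(E)=c\int_{f^{-1}(E)}|f'|^\beta(\sin v)^{\beta-3+8/\kappa}
\le c\Big(\int|f'|(\sin v)^{8/\kappa-1}\Big)^{2-\beta}\operatorname{Area}(E)^{\beta-1}.$$

By Koebe distortion, $|f'(u+iv)|\le C(\sin v)^{-3}|f'(u+i\pi/2)|$. Since $8/\kappa-4>-1$, the last integral is at most a constant times the Euclidean length of the hyperbolic geodesic between the endpoints. The Gehring–Hayman theorem [Pom92] bounds that length by $C\ell$. ∎

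**Lemma 10.** *Let $\Gamma$ be a simple path in $\mathbb D$ from $-1$ to $1$, and let $\delta>0$. With positive probability, SLE$_\kappa$ from $-1$ to $1$ satisfies $\rho(\eta,\Gamma)<\delta$ and $\mu(\mathbb D)<\delta$.*

*Proof.* We may take $\Gamma$ smooth and orthogonal to $\partial\mathbb D$. Run SLE in the $w$-neighbourhood of $\Gamma$ in $\mathbb D$, and let $w\to0$. Its expected content tends to zero by Lemma 9. Backtracking by a fixed distance requires an unforced crossing of extremal length at least $c/w$. By (S4), $\rho(\eta,\Gamma)\to0$ in probability. Now apply (S2). ∎

Fix $\lambda,L>0$ and a disc $B=B(c,r)$. Consider a curve $\alpha\subset B(c,2r)$ that meets $B(c,r/8)$.

- It is *light for $B$* if $\operatorname{Cont}(\alpha)<\lambda r^\beta$.
- It is *heavy for $B$* if $\operatorname{Cont}(\alpha)>Lr^\beta$, while its parts before and after its $B(c,r/8)$-arc each have content less than $\lambda r^\beta$.

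The next lemma will be applied to subarcs of a larger SLE, so content is measured by $\mu$.

**Lemma 11.** *There are $W\ge10$ and $p>0$, depending only on $\lambda$ and $L$, such that the following holds.*

*Let $D\supset\mathbb D$ be a Jordan domain minus two disjoint slits whose tips lie on $\partial\mathbb D$. Suppose that terminal segments of the slits are within $\rho$-distance $1/W$ of the straight segments from $-W$ to $-1$ and from $W$ to $1$. Suppose also that the rest of $\partial D$ lies outside $B(0,W/2)$.*

*Then SLE$_\kappa$ between the tips is light for $\mathbb D$ with probability at least $p$, and heavy for $\mathbb D$ with probability at least $p$.*

*Proof.* First consider $D_\infty=\mathbb C\setminus((-\infty,-1]\cup[1,\infty))$. By Lemma 10, with positive probability the curve closely follows $[-1,1]$ and has content less than $\lambda$. It is then light.

Keep the two parts of such a curve before and after its $B(0,1/10)$-arc, and resample that arc by (S1). Use (S2) with a subdomain of $B(0,1/5)$ in which the endpoints are separated by a serpentine channel of width $w$ and area at least $c$. Along the middle of this channel, the density in (S3) is at least $cw^{\beta-2}$. The expected content is therefore unbounded as $w\to0$. So the curve is heavy with positive probability.

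Now take any sequence of admissible domains $D_k$ with $W_k\to\infty$. They converge to $D_\infty$ in the Carathéodory sense, and their complements are uniformly locally connected in the spherical metric. Thus the uniformising maps $f_k:\overline{\mathbb D}\to\overline{D_k}$ converge uniformly [Pom92, Corollary 2.4]. We can normalise them to send $\mp1$ to the tips.

Couple the curves as images of a single SLE. They converge uniformly, and away from the tips their contents converge by (S3). By Lemma 9, applied to the chord between the tips, the expected content in $B(\pm1,\delta)$ is at most $C\delta^{2(\beta-1)}$, uniformly in $k$. So the contents of the relevant subarcs converge in probability. Both probabilities therefore have positive lower limit along the sequence, which proves the lemma. ∎

## 5. Ladders

### 5.1. Definitions and setup

Take $C_*$ from Proposition 7, and $L_0,m_0$ from Lemma 8. Fix $\lambda>0$ with $C_*^2\lambda<1$ and $C_*\lambda<m_0/10$. By summing (3.1), we can also take $\lambda$ so small that, for each $\sigma\in(0,1)$ and all large $n$, the following has probability at least $1/2$:

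> **(D)** For both signs and every $t=2^k\sigma\le32$ with $k\ge0$, each open path that meets $B(c^\pm,t)$ and has diameter at least $t/100$ has length greater than $3C_*\lambda\sigma^\beta$.

Put $L=C_*(L_0+2)$, and take $W,p$ from Lemma 11. **None of these constants depends on $N$.**

Let $N\ge2W$ be large, and set $\sigma=1/N$ and $R=30N$. Let $\Gamma$ be the part in $\overline{B(0,R)}$ of the polygonal path
$$(-\infty,1)\to(0,1)\to(0,2W)\to(2W,2W)\to(2W,-2W)\to(0,-2W)\to(0,-1)\to(-\infty,-1).$$

The *spots* are the discs $B_i^\pm=B((-20i,\pm1),\sigma)$ for $1\le i\le N$. The *bend* is $B_0=B(c_0,1)$, where $c_0=(2W,0)$. Let $Q_i$ be the open square of side $16$ centred at $(-20i,0)$, and let $Q_i^\pm$ be its open upper and lower halves.

**Definition 12.** A curve *has a ladder*, an event denoted by $\mathsf S$, if the following hold.

1. It meets the bend and all the spots. The corresponding $2N+1$ arcs occupy disjoint time intervals, in the same order as for $\Gamma$.
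2. Removing these arcs from its $B(0,R)$-arc leaves $2N+2$ closed subcurves, called *links*. Each link is at $\rho$-distance less than $\sigma^2$ from the corresponding link of $\Gamma$. The contents of the links sum to less than $\sigma^2$.
3. Each $B_i^\pm$-arc lies in $Q_i^\pm$ and has content less than $\sigma^\beta$.
4. The $B_0$-arc lies in $B(c_0,3)$.

Let $\mathsf A_i\subset\mathsf S$ be the event that, in addition, the $B_0$-arc is heavy for $B_0$ and the two $B_i^\pm$-arcs are light for $B_i^\pm$.

We write $\mathsf S(z)$ and $\mathsf A_i(z)$ for these events after the change of coordinates $w\mapsto(w-z)/\varepsilon$. We always assume that $B(z,2R\varepsilon)\subset U$. An *exterior function* at $z$ is a bounded non-negative Borel function of the two parts of the curve before and after its $B(z,R\varepsilon)$-arc.

### 5.2. Ladders of SLE

**Proposition 13.** *For SLE$_\kappa$, every $i$ and every exterior function $G$ at $z$,*
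$$\mathbb E[G;\mathsf A_i(z)]\ge p^3\,\mathbb E[G;\mathsf S(z)].$$

*Proof.* Resample the arcs of $B_0$, $B_i^+$ and $B_i^-$ in turn, using (S1). Suppose that the rest of the curve satisfies Definition 12. Then the remaining domain satisfies the hypotheses of Lemma 11, after a similarity taking the disc to $\mathbb D$.

With conditional probability at least $p$, the new arc is heavy or light as required. Such an arc satisfies its own condition in Definition 12 and meets none of the other discs. It also leaves $G$ unchanged. ∎

Let $\mathcal Z_\varepsilon$ consist of the points $z$ in an arbitrary translate of $3R\varepsilon\mathbb Z^2$ such that $B(z,2R\varepsilon)\subset U$. Set
$$S=\#\{z\in\mathcal Z_\varepsilon:\mathsf S(z)\},\qquad A_i=\#\{z\in\mathcal Z_\varepsilon:\mathsf A_i(z)\}.$$

**Lemma 14.** *Fix $N$. For SLE$_\kappa$, on the event $\{\eta\cap U\ne\emptyset\}$, we have $S\to\infty$ in probability as $\varepsilon\to0$.*

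*Proof.* Let $T$ be a stopping time with $\eta(T)\in U$. Let $f$ map the upper half-plane $\mathbb H$ onto the remaining domain $D_T$, sending $0$ to the tip and $\infty$ to the target. For small $\varepsilon$, take the least $y$ with $\operatorname{dist}(f(iy),\partial D_T)=100R\varepsilon$. Let $z$ be the grid point nearest to $f(iy)$. Then $z\to\eta(T)$ as $\varepsilon\to0$.

By Koebe's theorems, the map $\phi(w)=y^{-1}f^{-1}(z+\varepsilon w)$ belongs to a fixed compact family of univalent maps $B(0,50R)\to\mathbb H$.

Fix $\phi_0$ in this family. Prolong $\Gamma$ straight to $\partial B(0,3R)$. Extend its image under $\phi_0$ to a simple path from $0$ to $\infty$ that otherwise avoids $\phi_0(B(0,3R))$. By Lemma 10, SLE follows this path arbitrarily closely, with arbitrarily small content in that region, with positive probability. This produces a ladder for all $\phi$ near $\phi_0$. By compactness, $\mathbb P(\mathsf S(z)\mid\mathcal F_T)\ge c_N>0$.

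Now fix $K$. On all but an arbitrarily small part of $\{\eta\cap U\neq\emptyset\}$, there are stopping times $T_1<\dots<T_{K+1}$, not depending on $\varepsilon$, at which $\eta$ is in $U$. Since $\eta$ is simple, the ladder event associated with $T_k$ is decided by time $T_{k+1}$, up to an error whose probability vanishes as $\varepsilon\to0$. Hence $S$ asymptotically dominates a Binomial$(K,c_N)$ variable. Let $K\to\infty$. ∎

### 5.3. Ladders of the shortest path

The following is the main step.

**Proposition 15.** *There is a constant $C$ such that, for all large $N$, every $\varepsilon$, Lebesgue-almost every $z$ and every exterior function $G$ at $z$, the limit $\gamma$ satisfies*
$$\sum_{i=1}^N\mathbb E[G;\mathsf A_i(z)]\le CN^{9/10}\,\mathbb E[G;\mathsf S(z)].$$

*Proof.* By rescaling the domain and the mesh, we may take $z=0$ and $\varepsilon=1$.

*Step 1. Discrete events.* Let $\mathsf A_i^n$ be the event $\mathsf A_i$ for $\gamma_n$, with Cont replaced by len. In doing so, multiply each upper bound on content by $C_*$, and divide the lower bound by $C_*$.

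Let $J$ be the set of $j$ such that the first sites of $\gamma_n$ in $\overline{B_j^+}$ and $\overline{B_j^-}$ are joined by an open path in $Q_j$ of length at most $L_0+1$. Let $\mathsf O_i^n$ be the event that:

- condition 1 of Definition 12 holds, and $J=\{i\}$;
- the $B_0$-arc lies in $B(c_0,2)$;
- each $B_i^\pm$-arc lies in $B((-20i,0),7)\cap\{\pm y\ge\frac14\}$ and has length at most $C_*\lambda\sigma^\beta$.

The events $\mathsf O^n_i$ are disjoint. Fix $i$, and let $\Pi(\gamma_n)$ be the four subpaths left after removing the arcs of $B_i^+$, $B_0$ and $B_i^-$. We claim that, for all large $n$ and every $\pi$,
$$\mathbb P(\mathsf O_i^n,\ \Pi(\gamma_n)=\pi)\ge c\sigma^{9/10}\,\mathbb P(\mathsf A_i^n,\ \Pi(\gamma_n)=\pi).\tag{5.1}$$
In Steps 2–5, translate coordinates so that the centres of $B_i^\pm$ are $c^\pm$.

*Step 2. Barriers.* For a path $g$, let $\mathsf D_g$ be the event that the following hold once the sites of $g$ are regarded as closed:

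- condition (D) is satisfied;
- each of $A(0;5,6)$ and $A(c_0;\frac13,\frac12)$ contains a closed circuit around its centre.

We call these circuits *barriers*. Any open path that crosses a barrier meets $g$ there.

Given that $g$ is open, both $\mathsf D_g$ and $\{\gamma_n=g\}$ are decreasing in the other sites. By Harris' inequality and RSW, $\mathbb P(\mathsf D_g\mid\gamma_n=g)\ge c$.

Let $\mathsf E_0$ be the event that $\mathsf A_i^n$ holds, $\Pi(\gamma_n)=\pi$, and $\mathsf D_{\gamma_n}$ holds. Summing over $g$ gives
$$\mathbb P(\mathsf E_0)\ge c\,\mathbb P(\mathsf A_i^n,\ \Pi(\gamma_n)=\pi).$$

*Step 3. Opening the short circuit and the rung.* Put
$$O=V\cup B(c^+,\sigma/2)\cup B(c^-,\sigma/2)\cup B(c_0,1/4).$$
Order configurations so that open is larger than closed. Let $\mathsf E$ consist of those $\omega'$ for which some $\omega\in\mathsf E_0$ satisfies
$$\omega'\ge\omega\text{ on }O\setminus H,\qquad\omega'\le\omega\text{ on }H\setminus O,\qquad\omega'=\omega\text{ outside }O\cup H.$$

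Let $\mathsf G$ be the intersection of the events in Lemma 8(ii) with the event in Lemma 8(i), taken at $c_0$ with $m=m_0/10$. It depends only on the sites in $O\cup H$.

Both $\mathsf E$ and $\mathsf G$ are increasing on $O\setminus H$ and decreasing on $H\setminus O$. The event $\mathsf E$ does not depend on $O\cap H$. Condition on the sites in $O\cap H$ and outside $O\cup H$, and apply Harris' inequality. This gives
$$\mathbb P(\mathsf E\cap\mathsf G)\ge\mathbb P(\mathsf E)\mathbb P(\mathsf G)\ge c\sigma^{9/10}\,\mathbb P(\mathsf E_0).$$

*Step 4. The new shortest path coalesces with the old one.* Take $\omega'\in\mathsf E\cap\mathsf G$ and a corresponding $\omega$. Let $g'$ and $g$ be their shortest paths. Since $g$ avoids $H$, it is still open in $\omega'$.

An *excursion* is a maximal stretch of $g'$ disjoint from $g$, together with the adjacent sites of $g'$. Suppose that such a stretch avoids $O$. Then it is open in $\omega$. As $g$ is the unique minimiser in $\omega$, replacing the excursion by the corresponding part of $g$ would strictly improve $g'$. This applies also to an initial or final stretch.

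So every excursion meets $O$, and is therefore enclosed by a barrier. Its endpoints lie on $g$, either both in $B(c_0,2/3)$ or both in $B(0,7)$. In the first case they belong to the $B_0$-arc. In the second case, each belongs to a $B_i^\pm$-arc or to an adjacent link. We rule out two possibilities.

*The endpoints lie on opposite sides of the ladder.* Then the excursion crosses $H$, so its length exceeds $m_0$. Consider instead the route along $g$ that uses the new circuit around $c_0$ to skip the middle of the heavy arc. Its length is at most
$$C_*\sigma^2+2NC_*\sigma^\beta+2C_*\lambda+m_0/10.$$
Since $\beta>1$, this is less than $m_0$ for large $N$. That contradicts the minimality of $g'$.

*The endpoints lie on the same side, and one of them, $w$, is on a link.* For large $N$, the part of $g$ between them has length at most
$$C_*\sigma^2+C_*\lambda\sigma^\beta<2C_*\lambda\sigma^\beta.$$
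Let $u$ be the distance from $w$ to the centre $c^\pm$ on that side, so that $\sigma-1/n\le u\le8$. The link lies within $\sigma^2$ of a horizontal line, which makes angle $\pi/12$ with $\partial V$. Hence $\operatorname{dist}(w,O)\ge u/5$.

The portion of the excursion strictly between $w$ and its nearest visit to $O$ is open in $\omega$ and disjoint from $g$. Its diameter is at least $u/6$. By (D), with $t\in[2u,4u)$, its length exceeds $3C_*\lambda\sigma^\beta$. This is again a contradiction.

Thus both endpoints of every excursion lie in one and the same of the three arcs. Adjacent sites of $g$ are consecutive on $g$, since $g$ is a shortest path. Therefore $g'$ differs from $g$ only by replacing these three arcs.

*Step 5. The new configuration belongs to $\mathsf O_i^n$.* The new arc at the bend stays in $B(c_0,2)$. The new arcs at the two spots stay in $B(0,7)$ and are no longer than the old ones. In particular they are shorter than $m_0$, so they cannot reach $\{|y|<1/4\}$. No new arc meets any of the other discs. Hence $\Pi(g')=\pi$.

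The two old spot arcs are still open, and they cross the circuits at the ends of the rung. So $i\in J$.

For $j\ne i$, the two configurations agree on $Q_j$. If $j$ belonged to $J$, then in $\omega$ a path of length at most $L_0+1$ would bypass the $B_0$-arc of $g$. That arc has length greater than $L/C_*=L_0+2$, so this is impossible. Hence $J=\{i\}$, and (5.1) follows.

*Step 6. Passage to the limit.* For a fixed compact set and $r>0$, the points at distance exactly $r$ from it form a Lebesgue-null set. Apply this to the initial and final segments of $\gamma$ at rational times. It follows that, for almost every $z$, the first and last visits to all the discs above are almost surely continuous functions of the curve at $\gamma$.

Put $I_n=i$ on $\mathsf O_i^n$, and $I_n=0$ if none of these events occurs. Condition on the existence of $\gamma_n$, pass to a subsequence, and couple so that $(\gamma_n,I_n)\to(\gamma,I)$ almost surely.

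The geometric conditions in $\mathsf A_i$ are open at $\gamma$. Together with Proposition 7, this gives $\mathbb P(\mathsf A_i\setminus\mathsf A_i^n)\to0$. By (5.1),
$$\mathbb E[F(\Pi(\gamma));\mathsf A_i]\le CN^{9/10}\,\mathbb E[F(\Pi(\gamma));I=i]$$
for bounded continuous $F\ge0$. This is an inequality between finite Borel measures, so it holds for all Borel $F\ge0$.

Take $F$ to be $G$ times the indicator that all conditions of Definition 12, except those on the three removed arcs, are satisfied. This indicator equals one on $\mathsf A_i$.

On $\{I=i\}$, the three removed arcs satisfy their own conditions. The containments pass to the limit. By Proposition 7, the two spot arcs have content at most $C_*^2\lambda\sigma^\beta<\sigma^\beta$. Hence
$$\mathbb E[G;\mathsf A_i]\le CN^{9/10}\,\mathbb E[G;\mathsf S,\ I=i].$$
Summing over $i$ completes the proof. ∎

## 6. Singularity with respect to SLE

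*Proof of Theorem 2.* By Proposition 7, if $\gamma$ meets $U$, then it has a subarc in $U$ of upper Minkowski dimension $\beta$. If $\kappa\ne8(\beta-1)$, then $\eta$ almost surely has no such subarc. We may therefore assume that $\kappa=8(\beta-1)$.

Choose the translate defining $\mathcal Z_\varepsilon$ so that Proposition 15 holds at all its points. Put $\bar A=N^{-1}\sum_iA_i$. Both $S$ and $\bar A$ are functions of the restriction of the curve to $U$.

Let $S^z$ and $A_i^z$ be the counts with the point $z$ omitted. A ladder at $z$ stays in $B(z,(R+1)\varepsilon)$, and these discs are disjoint. So on $\mathsf S(z)$, both $S^z$ and $A_i^z$ agree with exterior functions at $z$.

For $\gamma$, apply Proposition 15 with $G=1/(1+S^z)$ and sum over $z$. This gives
$$\mathbb E_\gamma[\bar A/S;\ S\ge1]\le CN^{-1/10}.\tag{6.1}$$

For $\eta$, apply Proposition 13 with $G=1/(1+A_i^z)$. This gives
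$$\mathbb E_\eta\Big[\frac S{1+A_i}\Big]\le p^{-3}\sum_z\mathbb E_\eta\Big[\frac{\mathbf 1_{\mathsf A_i(z)}}{1+A_i^z}\Big]\le p^{-3}.$$
By convexity of $x\mapsto1/(1+x)$,
$$\mathbb E_\eta[S/(1+\bar A)]\le p^{-3}.\tag{6.2}$$

Let $\delta=N^{-1/20}$ and $E=\{S\ge1,\ \bar A\ge\delta S\}$. By (6.1), $\mathbb P_\gamma(E)\le C\delta$.

On $E^c\cap\{S\ge1/\delta\}$ we have $S/(1+\bar A)\ge1/(2\delta)$. So (6.2) and Lemma 14 give, for small enough $\varepsilon$,
$$\mathbb P_\eta(E^c,\ \eta\cap U\ne\emptyset)\le(2p^{-3}+1)\delta.$$

The constants $C$ and $p$ do not depend on $N$. Letting $N\to\infty$ shows that the two measures are mutually singular. ∎

## 7. Open problems

Theorem 2 concerns paths between sets that are connected with probability bounded below. We have not treated the conditioning that two given sites be connected.

**Problem 16.** Extend Theorem 2 to the geodesics of the CLE$_{\kappa'}$ metrics of [MY25] for all $\kappa'\in(4,8)$. The argument above uses independence, the bound $\beta<4/3$, and the fact that twice the boundary one-arm exponent is less than one.

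**Problem 17.** Proposition 7 compares length and Minkowski content up to constants. Is the limiting chemical length exactly a constant multiple of the Minkowski content of $\gamma$?

| Notation | Defined in | Role |
|---|---|---|
| $C_*$ | Proposition 7 | compares length with content |
| $m_0,\ L_0$ | Lemma 8 | lower and upper bounds on the length of a rung |
| $\lambda,\ L$ | Section 5.1 | thresholds for light and heavy arcs |
| $W,\ p$ | Lemma 11 | clearance and success probability for resampling |
| $N,\ \sigma,\ R$ | Section 5.1 | number of pairs of spots, their radius, size of a ladder |
| $\varepsilon$ | Section 5.2 | scale at which ladders are counted |

*Table 1. The parameters, in the order in which they are chosen.*
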